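# Strong Gaussian approximation for sampling without replacement

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove the Komlós–Major–Tusnády (KMT) approximation for a general finite population taken in random order. Suppose that $n$ centered vectors in $\mathbb R^d$ have isotropic covariance and are bounded in norm by $\tau$, or have an exponential tail on that scale. We couple their partial sums with a Brownian bridge so that the largest discrepancy is at most $C\tau\sqrt d\,\log n$, with exponential tails and an absolute constant $C$. Neither $\sqrt d$ nor $\log n$ can be improved on its own. Under a $q$-th moment condition we obtain the optimal rate $n^{1/q}$. To our knowledge, the logarithmic rate was previously available only for real populations with values in a fixed finite set. The proof also covers independent sampling. There it lowers the dimension dependence of the multivariate KMT theorem for sub-exponential vectors from a power of $d$ above five to $d\log d$.

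**Keywords**

Finite population, random permutation, strong approximation, Brownian bridge, concentration inequality, randomized experiment

## 1 Introduction

Randomized experiments, sample surveys and permutation tests share one source of randomness: a fixed list of units is put in random order. For a single sample size $k$, the sum of the first $k$ values is nearly Gaussian by the finite-population central limit theorem [11]. Many procedures, however, look at all $k$ together. An audit stops when the evidence suffices, a change-point test scans every split, and a new treatment is released to a growing share of a population. Such procedures call for an approximation of the whole path of partial sums.

For independent summands, Komlós, Major and Tusnády [14] gave the optimal answer. A random walk whose steps have an exponential moment can be kept within $O(\log n)$ of a Brownian motion for $n$ steps. For a finite population, the same rate is known when the values are real and confined to a fixed finite set [6, 3]. The embedding available for general populations gives errors of order $n^{1/4}$ [9]. As far as we know, the optimal rate has remained open even for bounded real populations.

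We settle this problem with a device from the analysis of Lasso-adjusted treatment effect estimates by Bloniarz, Liu, Zhang, Sekhon and Yu [4]. They needed to control the mean of a random subsample under moment conditions alone. Extending an argument of Massart [16], they cut the randomly ordered population into small groups and drew one unit independently from each group. Given the groups, the sample sum has independent terms, so its tails are governed by a sum of squares and not by the range. The remainder is a problem of the same kind, and the resulting recursion contracts geometrically.

We use this device to build a coupling. The population is halved repeatedly, and each halving is carried out by forming random pairs and tossing one coin per pair. Every halving thus becomes a Rademacher sum, which we couple with a Gaussian vector. A vector form of the inequality in [4] keeps the covariance of each half on target, using only fourth moments. A trimming rule preserves those fourth moments and pays for each large value only once.

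## 2 Framework and definitions

Let $\mu$ be a probability distribution on $\mathbb R^d$, and let $\zeta$ have law $\mu$. The sample $\xi_1,\dots,\xi_n$ is drawn in one of two ways.

- **Without replacement.** Here $\mu$ is uniform on a fixed list $z_1,\dots,z_N$ with $N\ge n$, repeats allowed. The sample consists of the first $n$ entries of a uniformly random rearrangement of the list.
- **With replacement.** The $\xi_i$ are independent with law $\mu$.

Our main case is the first one with $N=n$, in which the whole population is put in random order.

Let $\gamma_1,\dots,\gamma_n$ be independent $N(0,\sigma^2\mathrm{Id})$ vectors. A coupling is a construction of $(\xi_i)$ and $(\gamma_i)$ on one probability space. Its error is

$$
\Delta=\max_{0\le k\le n}\Big|\sum_{i\le k}(\xi_i-\bar\xi)-\sum_{i\le k}(\gamma_i-\bar\gamma)\Big|,
$$

where bars denote averages over all $n$ terms and $|\cdot|$ is the Euclidean norm. The Gaussian process in this display has the law of $\sigma\sqrt n\,\mathbb B(k/n)$, where $\mathbb B$ is a standard $d$-dimensional Brownian bridge. For a centered population with $N=n$ we have $\bar\xi=0$.

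## 3 Construction of the coupling

The construction uses a scale $\tau$, specified in Condition 2 below. In this section all vectors are measured in units of $\tau$.

The *block* of level 0 is the set of positions $\{1,\dots,n\}$. A block of $m\ge2$ consecutive positions has two children: its first $h=\lfloor m/2\rfloor$ positions and its last $h$ positions. If $m$ is odd, one *middle* position is left over. All blocks of level $j$ have the same size $m_j$, and we put $v_j=m_j\sigma^2$. For a block $I$ and vectors $y_i$, let $H_I(y)$ be the sum of the $y_i$ over the left child minus the sum over the right child. Define

$$
\phi(w)=|w|^2/d+|w|^4\,\mathbf 1\{|w|>1\}.
$$

We first draw the $n$ sampled units without their order and assign them to the block of level 0. Each unit carries a *working value*, initially its true value. The blocks are then processed one at a time, level by level. At a block $I$ of level $j$ with $m_j\ge2$, we take three steps.

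1. **Trim.** While the working values in the block satisfy $\sum\phi(w)>12v_j$, replace one of largest norm by zero. This replacement is inherited by the descendants of the block.
2. **Pair.** If $m_j$ is odd, give the middle position to a uniformly chosen unit. Match the other $2h$ units in pairs uniformly at random. Let $(w_r,w_r')$ be the working values of pair $r$, and put $\delta_r=w_r-w'_r$.
3. **Split.** Draw independent uniform signs $\epsilon_r$ jointly with a standard Gaussian vector $g_I$, so that $\sum_r\epsilon_r\delta_r$ is close to $\sigma\sqrt{2h}\,g_I$. The joint law is that of Lemma 1 in Appendix A. If $\epsilon_r=1$, the first unit of pair $r$ goes left and the second goes right. Otherwise they go the opposite ways.

Let $\xi_i$ be the true value of the unit that ends in position $i$. Given the past, each division of the units is uniform. Hence $(\xi_i)$ has the required law.

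Each $g_I$ is standard Gaussian given the past, so the $g_I$ are independent of one another and of the unordered sample. The linear forms $H_I$ are mutually orthogonal. We complete them to an orthogonal basis and assign fresh independent Gaussian vectors to the remaining coordinates. This produces independent $\gamma_i\sim N(0,\sigma^2\mathrm{Id})$ with

$$
H_I(\gamma)=\sigma\sqrt{2h}\,g_I\quad\text{for every block } I \text{ with two children}. \tag{1}
$$

## 4 Theoretical results

### 4.1 Notation

We write $\|\cdot\|_F$ for the Frobenius norm and $\|Y\|_p=(\mathbb E|Y|^p)^{1/p}$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. They never depend on $n$, $N$, $d$ or $\mu$.

### 4.2 Conditions

**Condition 1.** *Centering and isotropy.* $\mathbb E\zeta=0$ and $\mathbb E\zeta\zeta^T=\sigma^2\mathrm{Id}$, with $\sigma>0$.

**Condition 2.** *Exponential tail.* The number $\tau>0$ satisfies

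$$
\mathbb E\big[|\zeta|^2e^{|\zeta|/\tau}\,\mathbf 1\{|\zeta|>\tau\}\big]\le\sigma^2 .
$$

**Theorem 1.** *Assume Conditions 1 and 2. Under either sampling scheme, the coupling of Section 3 satisfies*

$$
\mathbb P\big(\Delta>C\tau\sqrt d\,x\big)\le e^{-x}\qquad\text{for all }x\ge\log\big(3+n\sigma^2/\tau^2\big).
$$

*The vectors $(\gamma_i)$ are independent of the unordered sample.*

The proof is in Appendix A. Every finite population satisfies Condition 2 for some $\tau$, and a suitable choice gives a bound in terms of polynomial moments.

**Corollary 1.** *Assume Condition 1 and sampling without replacement with $N=n$. Let $q\ge2$ and $L_q=(\sum_i|z_i|^q)^{1/q}$. There is a coupling such that*

$$
\mathbb P\big(\Delta>Cq\sqrt d\,L_q\,t\big)\le e^{-t}\qquad\text{for all }t\ge1 .
$$

For fixed $d$ and a bounded $q$-th population moment, the error is therefore of order $n^{1/q}$.

**Remark 1.** A bounded population satisfies Condition 2 with $\tau=\max_i|z_i|$. The number of distinct values plays no role. For $d=1$, Condition 2 is equivalent to Sakhanenko's condition $\mathbb E|\zeta|^3e^{|\zeta|/\tau}\le\tau\sigma^2$ [21], up to an absolute factor in $\tau$.

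**Remark 2.** For a population with covariance $\Sigma$, apply the theorem to $\Sigma^{-1/2}z_i$ on the range of $\Sigma$. The error is then measured in the Mahalanobis norm.

**Remark 3.** Let $\mathcal A$ be an event of positive probability that depends only on the unordered sample, such as a given value of $\sum_i\xi_i$. Conditioning on $\mathcal A$ does not change the law of $(\gamma_i)$. Theorem 1 therefore holds for the conditioned walk, with $x$ replaced by $x+\log(1/\mathbb P(\mathcal A))$ in the bound on $\Delta$.

## 5 Independent sampling and lower bounds

Under sampling with replacement, the centering in $\Delta$ can be removed.

**Theorem 2.** *Assume Conditions 1 and 2, and let the $\xi_i$ be independent. There is a coupling such that*

$$
\mathbb P\Big(\max_{k\le n}\Big|\sum_{i\le k}(\xi_i-\gamma_i)\Big|>C\tau\sqrt d\,x\Big)\le e^{-x}\qquad\text{for all }x\ge\log\big(3+n\sigma^2/\tau^2\big).
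$$

**Remark 4.** Suppose that $\sigma=1$ and that every coordinate satisfies $\mathbb Ee^{|\zeta_j|/K}\le2$, where $K\ge1$. Then $\|\zeta\|_p\le CKp\sqrt d$ for $p\ge2$, so Condition 2 holds with $\tau=CK\sqrt d\log(eKd)$. The error in Theorem 2 is of order $Kd\log(eKd)\log n$. If the coordinates are bounded by $K$, it is of order $Kd\log n$.

The next result shows that the orders above cannot be lowered.

**Theorem 3.** *Sample without replacement with $N=n$ even. The following hold for every coupling.*

1. *If $d=1$ and the population is half $+1$ and half $-1$, then $\mathbb P(\Delta\ge\frac1{10}\log n)\to1$ as $n\to\infty$.*
2. *If the population consists of $n/(2d)$ copies of each signed coordinate vector, then $\mathbb E\Delta\ge\sqrt d/16$.*
3. *Fix $q>2$, and in the first population replace one $+1$ and one $-1$ by $\pm n^{1/q}$. Then $L_q^q\le3n$ and $\mathbb P(\Delta\ge n^{1/q}/3)\to1$.*

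In the first two populations one may take $\tau=1$.

## 6 Related work

The dyadic scheme is due to Komlós, Major and Tusnády [14]. Sakhanenko [21] gave a version for independent real summands with absolute constants. Einmahl [8] and Zaitsev [25] treated independent vectors. Zaitsev obtained the rate $\log n$ with explicit dependence on the dimension, through a power of $d$ larger than five. Theorem 2 improves that dependence for identically distributed summands, although his theorem also allows the distributions to differ. Mies and Steland [17] allow growing dimension and dependent summands, at polynomial rates in $n$. Ye and Austern [24] give computable bounds for bounded independent scalars, with an extra logarithm.

For finite populations, weak convergence to the Brownian bridge goes back to Rosén [20]. Einmahl and Mason [9] obtained weighted approximations by Skorokhod embedding, and Barbour and Janson [1] obtained rates for smooth functionals. The closest results to Theorem 1 are those of Chatterjee [6], for populations with values $\pm1$, and Bhattacharjee and Goldstein [3], for values in a fixed finite subset of the line, with constants depending on that set. Like them, we condition on the units in a block before splitting it. Dimitrov and Wu [7] treat real random walks conditioned on their endpoint. Berry–Esseen bounds for design-based inference at a single sample size appear in [23, 22].

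Our Lemma 1 adapts the method of Bonis [5], which combines the transport flow of Otto and Villani [18] with a Hermite expansion; see also Fang and Koike [10]. The first lower bound in Theorem 3 uses the classical argument based on long increments [2], and the second uses the lattice example of Zhai [26].

## 7 Illustration: staged experiments

Consider the Neyman–Rubin model of [4], with fixed potential outcomes and fixed adjustment vectors. Let $e_i=(e_i^{(a)},e_i^{(b)})^T$ be the centered residuals of unit $i$ under treatment and control, and let $\Omega=n^{-1}\sum_ie_ie_i^T$. Order the units at random. Let $\widehat{ATE}_k$ be the adjusted estimate of the average treatment effect when the first $k$ units are treated. If $S_k$ is the sum of the first $k$ residual vectors, then

$$
\widehat{ATE}_k-ATE=c_k^TS_k,\qquad c_k=\Big(\frac1k,\frac1{n-k}\Big)^T .
$$

Suppose that $n\ge3$, that $\Omega$ is invertible, and that $|\Omega^{-1/2}e_i|\le M$ for all $i$. Put $Z_k=\sqrt n\,c_k^T\Omega^{1/2}\mathbb B(k/n)$, whose variance is $s_k^2=k(n-k)|\Omega^{1/2}c_k|^2/n$. Apply Theorem 1 with $d=2$ and $x=2\log n$. With probability at least $1-n^{-2}$,

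$$
\frac{|\widehat{ATE}_k-ATE-Z_k|}{s_k}\le\frac{CM\log n}{\sqrt{\min(k,n-k)}}\qquad\text{for all }1\le k<n .
$$

One Gaussian process thus describes the estimate at all stages in which both groups are much larger than $M^2\log^2n$.

## 8 Discussion

The KMT rates hold for general finite populations, in every dimension and with absolute constants. The dependence created by sampling without replacement costs nothing in order of magnitude.

Three questions remain. Theorem 3 shows that $\sqrt d$ and $\log n$ are each necessary, but not that their product is. We have not computed the constant $C$, which would be needed for finite-sample confidence bands. Finally, our argument does not cover partial sums $\sum_{i\le k}a_{i,\pi(i)}$ of a general array under a random permutation $\pi$.

## Appendix A. Proofs of Theorems 1, 2, 3 and Corollary 1

Except in the proof of Corollary 1, we rescale so that $\tau=1$. We use four published facts.

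- **(T1)** [12, Theorem 4, whose proof applies to vectors.] For a vector-valued function $f$ and a continuous convex $\psi$, the expectation of $\psi(\sum_{i\in K}f(\xi_i))$ is no larger without replacement than with replacement.
- **(T2)** [13] For nonnegative nondecreasing functions $f_i$, negative association gives $\mathbb E\prod_if_i(|\xi_i|)\le\prod_i\mathbb Ef_i(|\zeta|)$.
- **(T3)** [19, Section 3] In a Hilbert space, independent centered $Y_i$ satisfy
$$\mathbb E\cosh\Big|\sum_i Y_i\Big|\le\exp\sum_i\mathbb E\big(e^{|Y_i|}-1-|Y_i|\big).$$
A martingale $M$ started at zero, with differences bounded in norm by constants $c_t$, satisfies $\mathbb P(|M|\ge y)\le2\exp(-y^2/(2\sum_t c_t^2))$.
- **(T4)** [15, Section 3.2] A Hilbert-valued Rademacher sum ($k=1$), or an element of the $k$-th Gaussian chaos, satisfies $\|Y\|_p\le p^{k/2}\|Y\|_2$ for $p\ge2$.

Condition 2 gives $d\sigma^2\le1+\sigma^2/e$. Together with $u^2\le e^u$ for $u\ge0$, it yields

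$$
d\sigma^2\le2,\qquad \mathbb E|\zeta|^4\mathbf 1\{|\zeta|>1\}\le\sigma^2,\qquad \mathbb E\phi(\zeta)\le2\sigma^2,\qquad \mathbb E|\zeta|^2e^{|\zeta|/2}\le3d\sigma^2. \tag{2}
$$

By (T1) and (T3), every set $K$ of positions satisfies

$$
\mathbb E\cosh\Big(\theta\Big|\sum_{i\in K}\xi_i\Big|\Big)\le\exp\big(C\theta^2d|K|\sigma^2\big),\qquad0\le\theta\le\tfrac12. \tag{3}
$$

The same bound holds for $(\gamma_i)$, since $d\sigma^2\le2$. After trimming, the working values in a block of level $j$ satisfy

$$
\sum|w|^k\le12dv_j\quad(k=2,3,4),\qquad\sum|w|^4\mathbf 1\{|w|>1\}\le12v_j. \tag{4}
$$

The following lemma supplies the joint law in Step 3 of the construction, where it is applied with $v=2h\sigma^2$.

**Lemma 1.** *Let $\delta_1,\dots,\delta_h\in\mathbb R^d$ and $v>0$. Put*

$$
\Gamma=\sum_r\delta_r\delta_r^T,\qquad D=\|\Gamma-v\,\mathrm{Id}\|_F,\qquad\Theta=\Big\|\sum_r|\delta_r|^2\delta_r\delta_r^T\Big\|_F .
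$$

*There is one coupling of independent uniform signs $(\epsilon_r)$ with $g\sim N(0,\mathrm{Id})$ such that, for all $p\ge2$,*

$$
\Big\|\sum_r\epsilon_r\delta_r-\sqrt v\,g\Big\|_p\le C\sqrt p\,\frac D{\sqrt v}+Cp\Big(d+\frac{\operatorname{tr}\Gamma}v\Big)^{1/4}\Big(\frac\Theta v\Big)^{1/2}.
$$

### A.1 Proof of Theorem 1

Fix $x\ge\log(3+v_0)$, so that $x>1$. We write $Y=O_*(y)$ if $\mathbb P(Y>Cy)\le Ce^{-3x}$. By Markov's inequality, $\mathbb Ee^{cY}\le Ce^{Cx}$ implies $Y=O_*(x)$.

A block $I=\{i_0+1,\dots,i_0+m\}$ *covers* the integers $k$ with $i_0\le k\le i_0+m$. For such $k$, let

$$
B_I(y)=\sum_{i_0<i\le k}(y_i-\bar y_I),
$$

where $\bar y_I$ is the average over $I$. Every $k$ covered by $I$ is covered by one of its children.

Short blocks need no coupling.

**Lemma 2.** *If $|I|\sigma^2\le6x$, then $\max_k|B_I(\xi)|$ and $\max_k|B_I(\gamma)|$ are $O_*(\sqrt d\,x)$.*

Let $J$ be the first level with $v_J\le6x$. If $J=0$, Lemma 2 gives $\Delta=O_*(\sqrt d\,x)$. Suppose that $J\ge1$. For $j<J$, (2) gives $m_j>3$, and therefore

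$$
v_j/3\le v_{j+1}\le v_j/2,\qquad v_J>2x,\qquad 2^J\le v_0\le e^x,\qquad J\le2x .
$$

Fix a chain of blocks $I_0\supset I_1\supset\dots\supset I_J$, one from each level. We use the following quantities.

- $R_j$ is the total norm of the values trimmed at $I_j$.
- $M_j$ is the norm of the true value in the middle position of $I_j$, or zero if there is none.
- $\Gamma_j$, $D_j$ and $\Theta_j$ are the quantities of Lemma 1 at $I_j$, with $v=2v_{j+1}$.
- $\kappa_j=D_j/\sqrt{dv_j}$.
- $\Xi_j=|\sum_r\epsilon_r\delta_r-H_{I_j}(\gamma)|$ is the error of the split at $I_j$.

**Lemma 3.** $\sum_{j\le J}R_j+\sum_{j<J}M_j=O_*(x)$.

**Lemma 4.** $\sum_{j<J}\kappa_j^2=O_*(x)$.

The lemmas are proved in Appendix B.

*The errors of the splits.* Condition on everything up to and including the pairing at $I_j$. By (4), $\operatorname{tr}\Gamma_j\le24dv_j$. Pairs whose two values have norm at most 1 contribute at most $4\|\Gamma_j\|_F$ to $\Theta_j$. The other pairs contribute at most $16\cdot12v_j$, again by (4). Hence $\Theta_j\le C(\sqrt d\,v_j+D_j)$. By (1), Lemma 1 and the inequality of arithmetic and geometric means,

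$$
\|\Xi_j\|_p\le C\big(\sqrt p\,D_j/\sqrt{v_j}+p\sqrt d+pD_j/v_j\big).
$$

For $p\le v_j$, the third term is at most the first. For $p>v_j$, the triangle inequality and (T4) give $\|\Xi_j\|_p\le C\sqrt{pdv_j}\le Cp\sqrt d$. So for all $p\ge2$,

$$
\|\Xi_j\|_p\le C\sqrt d\,(\sqrt p\,\kappa_j+p)\le C\sqrt d\,(\kappa_j^2+p).
$$

By Markov's inequality, the conditional probability that $\Xi_j/\sqrt d>eC(\kappa_j^2+p)$ is at most $e^{-p}$. Consequently the conditional expectation of $\exp\{c(\Xi_j/\sqrt d-C\kappa_j^2)\}$ is at most 2, for suitable $c$ and $C$. The product of these variables along the chain has expectation at most $2^J\le e^x$. With Lemma 4, this gives

$$
\sum_{j<J}\Xi_j=O_*(\sqrt d\,x). \tag{5}
$$

*Summing along the chain.* Let $I'$ be the child of $I$ that covers $k$, and let $t\in[0,h]$ be the distance from $k$ to the endpoint shared by $I$ and $I'$. Direct calculation gives

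$$
B_I(y)=B_{I'}(y)+\frac t{2h}\big\{H_I(y)\mp(y_{\rm mid}-\bar y_I)\big\}. \tag{6}
$$

The sign is $-$ for the left child and $+$ for the right child. The middle term is absent when $|I|$ is even.

Let $k$ be covered by $I_J$. For each $j<J$, apply (6) to $\gamma$, and to the working values of $I_j$ placed in their final positions. For the working values, $H_{I_j}$ equals $\sum_r\epsilon_r\delta_r$, and their average has norm at most $C$ by (2) and (4).

All coefficients of $B_I$ lie in $[-1,1]$. Trimming at $I_j$ therefore changes $B_{I_j}$ by at most $R_j$. Restoring the true values in $I_J$ changes $B_{I_J}$ by at most $\sum_jR_j$. It follows that

$$
\begin{aligned}
|B_{I_0}(\xi)-B_{I_0}(\gamma)|\le{}&\sum_{j<J}\big(\Xi_j+M_j+C+|\gamma_{{\rm mid}(I_j)}-\bar\gamma_{I_j}|\big)\\
&+2\sum_{j\le J}R_j+|B_{I_J}(\xi)|+|B_{I_J}(\gamma)| .
\end{aligned}
$$

The Gaussian vectors $\gamma_{{\rm mid}(I_j)}-\bar\gamma_{I_j}$ come from orthogonal linear forms, so they are independent. Each has mean square norm at most $d\sigma^2\le2$. The sum of their norms is thus $O_*(x)$. By (5) and Lemmas 2 and 3, the maximum of the right side over the $k$ covered by $I_J$ is $O_*(\sqrt d\,x)$.

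There are $2^J\le e^x$ chains. In all cases we obtain $\mathbb P(\Delta>C\sqrt d\,x)\le C_0e^{-2x}$, with an absolute $C_0\ge1$. The coupling does not depend on $x$, so replacing $x$ by $(1+\log C_0)x$ proves the bound. The independence assertion was shown in Section 3. ∎

### A.2 Proof of Corollary 1

Put $\rho=\sigma\sqrt n/L_q$, and note that $|z_i|\le L_q$ for every $i$. If $\rho\le e$, apply Theorem 1 with $\tau=L_q$ and $x=3t$.

If $\rho>e$, take $\tau=qL_q/\log\rho$. Using $u\le e^u$ with $u=(\log\rho)/q$,

$$
\sum_i|z_i|^2e^{|z_i|/\tau}\mathbf 1\{|z_i|>\tau\}\le\rho^{1/q}\tau^{2-q}L_q^q=\rho^{1/q}\Big(\frac{\log\rho}q\Big)^{q-2}L_q^2\le\rho^2L_q^2=n\sigma^2 .
$$

So Condition 2 holds. Moreover $\log(3+n\sigma^2/\tau^2)\le\log(3+\rho^4/4)\le4\log\rho$. Apply Theorem 1 with $x=4t\log\rho$. ∎

### A.3 Proof of Theorem 2

Apply Theorem 1 to $n'=n\lceil1+n\sigma^2\rceil$ independent draws, and call the error $\Delta'$. Since $3+n'\sigma^2\le(3+n\sigma^2)^2$, we may use $3x$ in place of $x$. Thus $\Delta'\le C\sqrt d\,x$ except with probability $e^{-3x}\le e^{-x}/3$. For $k\le n$,

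$$
\Big|\sum_{i\le k}(\xi_i-\gamma_i)\Big|\le\Delta'+\frac n{n'}\Big|\sum_{i\le n'}\xi_i\Big|+\frac n{n'}\Big|\sum_{i\le n'}\gamma_i\Big| .
$$

Use (3) with $\theta=n/(2n'\sqrt d)$. Its right side is at most $C$, because $n^2\sigma^2\le n'$. Hence each of the last two terms is at most $C\sqrt d\,x$ except with probability $e^{-x}/3$. ∎

### A.4 Proof of Theorem 3

(1) Let $m=\lfloor\frac14\log n\rfloor$, and take $\lfloor n/m\rfloor$ disjoint windows of $m$ positions. The sum of the $\gamma_i$ over a window exceeds $2m$ with probability at least $cn^{-1/2}/\sqrt{\log n}$. With probability tending to one, this happens in some window. The sum of the $\xi_i$ over that window is at most $m$, and $m\bar\gamma\to0$ in probability. Hence $2\Delta\ge m-o_P(1)$.

(2) At $k=n/2$ the partial sum lies in $\mathbb Z^d$. Each coordinate of the Gaussian bridge has variance $n/(4d)\ge1/2$, so its density modulo 1 is at most 2. Its distance to $\mathbb Z$ therefore exceeds $1/8$ with probability at least $1/2$, and has mean at least $1/16$. The claim follows from $|y|\ge d^{-1/2}\sum_j|y_j|$.

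(3) One increment of the partial sums equals $n^{1/q}$. Since $\sigma^2\le3$, we have $\max_i|\gamma_i-\bar\gamma|=O_P(\sqrt{\log n})$. Hence $2\Delta\ge n^{1/q}-O_P(\sqrt{\log n})$. ∎

## Appendix B. Proofs of Lemmas

### B.1 Proof of Lemma 1

By scaling, take $v=1$. We may assume $\Theta>0$, since otherwise all $\delta_r$ vanish and $D=\sqrt d$. Let $H=\sum_r\epsilon_r\delta_r$, and for now take $g$ independent of the signs.

*The coupling.* For $0<\theta\le\pi/2$, define

$$
X_\theta=\cos\theta\,H+\sin\theta\,g,\qquad V_\theta(y)=\mathbb E[-\sin\theta\,H+\cos\theta\,g\mid X_\theta=y].
$$

The laws of $X_\theta$ solve the continuity equation with velocity $V_\theta$. We have $V_\theta(y)=y\cot\theta-\mathbb E[H\mid X_\theta=y]/\sin\theta$, and $H$ is bounded. So $V_\theta$ is Lipschitz in $y$, uniformly for $\theta$ away from zero.

Run the flow of $V_\theta$ backwards from a standard Gaussian vector $U_{\pi/2}$. Then $U_\theta$ has the law of $X_\theta$. Since $\|V_\theta(U_\theta)\|_p\le\|H\|_p+\|g\|_p$, the limit $U_0$ exists and has the law of $H$. Draw the signs from their conditional law given $H=U_0$. This coupling does not depend on $p$ and is measurable in $(\delta_r)$. Minkowski's inequality and the substitution $s=\cot\theta$ give

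$$
\|U_0-U_{\pi/2}\|_p\le\int_0^\infty\frac{N_p(s)}{(1+s^2)^{3/2}}\,ds,\qquad N_p(s)=\big\|\mathbb E[sg-H\mid Y]\big\|_p, \tag{7}
$$

where $Y=sH+g$.

*An identity.* Flipping $\epsilon_r$ and then shifting $g$ shows that, for bounded measurable $\psi$,

$$
\mathbb E[\epsilon_r\psi(Y)]=-\mathbb E[\epsilon_r\psi(Y-2s\epsilon_r\delta_r)]=-\mathbb E[\epsilon_rL_r\psi(Y)],
$$

where $L_r=\exp(-2s\epsilon_r\langle g,\delta_r\rangle-2s^2|\delta_r|^2)$. Hence

$$
\mathbb E[\epsilon_r\mid Y]=\tfrac12\,\mathbb E[\epsilon_r(1-L_r)\mid Y]. \tag{8}
$$

The Hermite expansion of $L_r$ is $\sum_{k\ge0}(-2s\epsilon_r)^kW_k(\delta_r)/k!$. Here $W_k(u)$ lies in the $k$-th chaos of $g$, with $W_0=1$, $W_1(u)=\langle g,u\rangle$ and $\mathbb EW_k(u)W_k(u')=k!\langle u,u'\rangle^k$.

Put $\rho=1/(2s\sqrt p)$. Call $r$ small if $|\delta_r|\le\rho$, and large otherwise. Let $H_{\rm large}$ and $\Gamma_{\rm small}$ be the corresponding parts of $H$ and $\Gamma$. Applying (8) to the small indices gives

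$$
\mathbb E[sg-H\mid Y]=\mathbb E\Big[s(\mathrm{Id}-\Gamma_{\rm small})g-H_{\rm large}+\sum_{k\ge2}A_k\;\Big|\;Y\Big],
$$

where

$$
A_k=\frac{(-2s)^k}{2\,k!}\sum_{r\ \rm small}\epsilon_r^{k+1}W_k(\delta_r)\,\delta_r .
$$

*Bounding the terms.* Let $\Lambda=\sum_r|\delta_r|^4$. The large part of $\Gamma$ is dominated by $\rho^{-2}\sum_r|\delta_r|^2\delta_r\delta_r^T$ in the positive semidefinite order. So (T4) gives

$$
\|s(\mathrm{Id}-\Gamma_{\rm small})g\|_p\le s\sqrt p\,(D+\Theta/\rho^2),\qquad\|H_{\rm large}\|_p\le\sqrt{p\Lambda}/\rho .
$$

Let $T_k=\sum_{r\ \rm small}\epsilon_r^{k+1}\delta_r^{\otimes(k+1)}$, with the Euclidean norm on tensors. Given the signs, $\mathbb E|A_k|^2=(2s)^{2k}|T_k|^2/(4\,k!)$. By (T4),

$$
\|A_k\|_p\le\frac{\rho^{-k}}{2\sqrt{k!}}\,\|T_k\|_p .
$$

For even $k$, $T_k$ is a Rademacher sum, and $\|T_k\|_p\le\sqrt{p\Lambda}\,\rho^{k-1}$. For odd $k\ge3$, it is deterministic, and

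$$
|T_k|^2=\sum_{r,r'\ \rm small}\langle\delta_r,\delta_{r'}\rangle^{k+1}\le\rho^{2(k-3)}\sum_{r,r'}|\delta_r|^2|\delta_{r'}|^2\langle\delta_r,\delta_{r'}\rangle^2=\rho^{2(k-3)}\Theta^2 .
$$

Summing over $k$ yields

$$
N_p(s)\le C\big(s\sqrt p\,D+sp\sqrt\Lambda+s^3p^{3/2}\Theta\big). \tag{9}
$$

With $b=d+\operatorname{tr}\Gamma$, we also have $N_p(s)\le(1+s)\sqrt{pb}$ by (T4). Use (9) for $s\le s_0$ and this last bound for $s>s_0$. The integral in (7) is then at most

$$
C\big(\sqrt p\,D+p\sqrt\Lambda+s_0p^{3/2}\Theta+\sqrt{pb}/s_0\big).
$$

Choose $s_0^2=\sqrt b/(p\Theta)$. Since $\Lambda=\operatorname{tr}\sum_r|\delta_r|^2\delta_r\delta_r^T\le\sqrt d\,\Theta$, the result follows. ∎

### B.2 Proof of Lemma 2

Let $m=|I|\ge2$, and write $B(t)$ for $B_I(\xi)$ at $k=i_0+t$. Given the unordered contents of $I$, the sequence $mB(t)/(m-t)$, $t<m$, is a martingale. Its norm dominates $|B(t)|$.

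At $t_0=\lfloor m/2\rfloor$, this norm is at most $2(|S'|+|S''|)$, where $S'$ and $S''$ are the sums of the first $t_0$ values and of all $m$ values in $I$. By convexity and (3), with $\theta=1/(8\sqrt d)$,

$$
\mathbb E\cosh\big(2\theta(|S'|+|S''|)\big)\le\exp(Cm\sigma^2)\le e^{Cx}.
$$

Doob's inequality gives $\max_{t\le t_0}|B(t)|=O_*(\sqrt d\,x)$. Reversing the order of the positions handles $t>t_0$. The same proof applies to $\gamma$. ∎

### B.3 Proof of Lemma 3

For $j\le J$, put $\ell_j=(v_j/x)^{1/4}\ge1$. Let $\mathcal E$ be the event that

$$
\sum_{i\in I_j}\phi(\xi_i)\mathbf 1\{|\xi_i|\le\ell_j\}\le12v_j\qquad\text{for all }j\le J .
$$

The summands lie in $[0,2v_j/x]$, and their total expectation is at most $2v_j$ by (2). Chernoff's bound with parameter $x/(2v_j)$, together with (T1), shows that each inequality fails with probability at most $e^{2x-6x}$. Hence $\mathbb P(\mathcal E^c)\le Ce^{-3x}$.

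On $\mathcal E$, every value trimmed at $I_j$ has norm greater than $\ell_j$, because trimming stops at the latest when those values are gone. For a position $i$, let $j(i)$ be the largest $j\le J$ with $i\in I_j$. A unit is trimmed at most once, and $\ell_j$ decreases in $j$. So on $\mathcal E$,

$$
\sum_{j\le J}R_j\le R^*:=\sum_{i=1}^n|\xi_i|\,\mathbf 1\{|\xi_i|>\ell_{j(i)}\}.
$$

Since $v_{j+1}\le v_j/2$, we have $\sum_{j\le J}m_j\mathbf 1\{\ell_j<u\}\le2xu^4\sigma^{-2}\mathbf 1\{u>1\}$. By (T2) and Condition 2,

$$
\log\mathbb Ee^{R^*/2}\le\sum_{j\le J}m_j\,\mathbb E\big[e^{|\zeta|/2}\mathbf 1\{|\zeta|>\ell_j\}\big]\le\frac{2x}{\sigma^2}\,\mathbb E\big[|\zeta|^4e^{|\zeta|/2}\mathbf 1\{|\zeta|>1\}\big]\le Cx .
$$

Thus $R^*=O_*(x)$. The middle positions are deterministic and distinct, so (T2) also gives $\mathbb E\exp(\sum_jM_j/2)\le(\mathbb Ee^{|\zeta|/2})^J\le4^J$. ∎

### B.4 Proof of Lemma 4

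Define $f(w)=(w,\;ww^T-\sigma^2\mathrm{Id})$, with values in the Hilbert space $\mathbb R^d\oplus\mathbb R^{d\times d}$. Then

$$
\mathbb Ef(\zeta)=0,\qquad|f(0)|\le2,\qquad|f(w)-f(0)|^2=|w|^2+|w|^4\le2d\phi(w).
$$

Let $F_j$ be the sum of $f(w)$ over the working values of $I_j$ after trimming, and put $\alpha_j=|F_j|/\sqrt{dv_j}$.

Consider any subset of these working values, with total norm at most $r$. By (4), the Cauchy–Schwarz inequality and $v_j\ge x$,

$$
\sum_{\rm subset}|f(w)-f(0)|\le r+\Big(r\sum|w|^3\Big)^{1/2}\le C\sqrt{dv_j}\;u(r),\qquad u(r)=1+\frac r{\sqrt x}+\sqrt r. \tag{10}
$$

Put $u_j=u(R_{j+1}+M_j)$. Lemma 3 gives $\sum_{j<J}u_j^2=O_*(x)$.

*Level zero.* Let $Y_i=f(\xi_i\mathbf 1\{|\xi_i|\le\ell_0\})$. On the event $\mathcal E$ of Section B.3, $F_0$ differs from $\sum_iY_i$ only through untrimmed values of norm greater than $\ell_0$. These have total norm at most $R^*$. By (10), they contribute $O_*(\sqrt{dv_0x})$.

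By (2),

$$
n|\mathbb EY_1|\le2n\,\mathbb E|\zeta|^2\mathbf 1\{|\zeta|>\ell_0\}\le2v_0/\ell_0^2=2\sqrt{v_0x}.
$$

Also $|Y_1-\mathbb EY_1|\le3\sqrt{v_0/x}$ and $\mathbb E|Y_1-\mathbb EY_1|^2\le4d\sigma^2$. With $\theta=\frac13\sqrt{x/(dv_0)}$, (T1) and (T3) give $\mathbb E\cosh(\theta|\sum_i(Y_i-\mathbb EY_i)|)\le e^x$. Therefore $\alpha_0^2=O_*(x)$.

*The recursion.* Let $F_j'=F_j-f(w_{\rm mid})$ be the sum over the paired units of $I_j$, with $F_j'=F_j$ if there is no middle position. Before trimming, the sum of $f$ over $I_{j+1}$ equals

$$
\tfrac12F_j'\pm\tfrac12\eta_j,\qquad\eta_j=\sum_r\epsilon_r\big(f(w_r)-f(w'_r)\big).
$$

By (4), $\sum_r|f(w_r)-f(w_r')|^2\le48dv_j$. Given the pairs, (T3) shows that $X_j=|\eta_j|/\sqrt{dv_j}$ satisfies $\mathbb Ee^{cX_j^2}\le2$. This is the blocking inequality of [4, Lemma 1] for a half sample, in Hilbert space. Iterating along the chain gives $\sum_{j<J}X_j^2=O_*(x)$.

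The middle value of $I_j$ and the values trimmed at $I_{j+1}$ are working values of $I_j$, so (10) applies to them. Since $v_j\le3v_{j+1}$,

$$
\alpha_{j+1}\le\frac{\sqrt3}2\,\alpha_j+C(X_j+u_j).
$$

As $\sqrt3/2<1$, the triangle inequality in $\ell_2$ yields

$$
\sum_{j\le J}\alpha_j^2\le C\Big(\alpha_0^2+\sum_{j<J}X_j^2+\sum_{j<J}u_j^2\Big)=O_*(x). \tag{11}
$$

*The pairing.* Condition on the past and on the middle unit of $I_j$. Let $T$ and $Q$ be the sums of $w$ and $ww^T$ over the $2h$ paired units. Then $F'_j=(T,\;Q-2v_{j+1}\mathrm{Id})$, and $|F_j'|\le\sqrt{dv_j}\,(\alpha_j+Cu_j)$ by (10). Moreover,

$$
\Gamma_j=Q-\Pi,\qquad\Pi=\sum_r\big(w_rw_r'^T+w_r'w_r^T\big),\qquad\mathbb E\Pi=\frac{TT^T-Q}{2h-1}.
$$

By (2) and (4), both $|T|/(2h-1)$ and $\|Q\|_F/(2h-1)$ are at most $C$. Hence

$$
\kappa_j\le C(\alpha_j+u_j+X'_j),\qquad X'_j=\|\Pi-\mathbb E\Pi\|_F/\sqrt{dv_j}. \tag{12}
$$

Reveal the matching one pair at a time, always choosing an unmatched unit $i$ of largest working norm and revealing its partner. Compare two possible partners $a$ and $b$. Replacing the pairs $\{i,a\},\{b,c\}$ by $\{i,b\},\{a,c\}$ is a bijection between the two sets of completions. It changes $\Pi$ by $(w_i-w_c)(w_b-w_a)^T$ plus its transpose, where the subscripts now index units. This change has Frobenius norm at most $8|w_i|^2$.

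At step $t$, $|w_i|$ is at most the $t$-th largest norm in the block. The Doob martingale of $\Pi$ therefore has differences bounded by constants $c_t$ with

$$
\sum_tc_t^2\le64\sum|w|^4\le Cdv_j .
$$

By (T3), the conditional expectation of $e^{cX_j'^2}$ is at most 2. Iterating gives $\sum_{j<J}X_j'^2=O_*(x)$. Together with (11) and (12), this proves the lemma. ∎

## References

1. A. D. Barbour and S. Janson. A functional combinatorial central limit theorem. *Electron. J. Probab.* 14, 2009.
2. P. Bártfai. Die Bestimmung der zu einem wiederkehrenden Prozess gehörenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. *Studia Sci. Math. Hungar.* 1, 1966.
3. C. Bhattacharjee and L. Goldstein. On strong embeddings by Stein's method. *Electron. J. Probab.* 21, 2016.
4. A. Bloniarz, H. Liu, C.-H. Zhang, J. Sekhon and B. Yu. Lasso adjustments of treatment effect estimates in randomized experiments. arXiv:1507.03652, 2015.
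5. T. Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *Probab. Theory Related Fields* 178, 2020.
6. S. Chatterjee. A new approach to strong embeddings. *Probab. Theory Related Fields* 152, 2012.
7. E. Dimitrov and X. Wu. KMT coupling for random walk bridges. *Probab. Theory Related Fields* 179, 2021.
8. U. Einmahl. Extensions of results of Komlós, Major, and Tusnády to the multivariate case. *J. Multivariate Anal.* 28, 1989.
9. U. Einmahl and D. M. Mason. Approximations to permutation and exchangeable processes. *J. Theoret. Probab.* 5, 1992.
10. X. Fang and Y. Koike. From $p$-Wasserstein bounds to moderate deviations. *Electron. J. Probab.* 28, 2023.
11. J. Hájek. Limiting distributions in simple random sampling from a finite population. *Publ. Math. Inst. Hungar. Acad. Sci.* 5, 1960.
12. W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58, 1963.
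13. K. Joag-Dev and F. Proschan. Negative association of random variables, with applications. *Ann. Statist.* 11, 1983.
14. J. Komlós, P. Major and G. Tusnády. An approximation of partial sums of independent RV's and the sample DF, I and II. *Z. Wahrsch. Verw. Gebiete* 32, 1975, and 34, 1976.
15. M. Ledoux and M. Talagrand. *Probability in Banach Spaces.* Springer, 1991.
16. P. Massart. Rates of convergence in the central limit theorem for empirical processes. *Ann. Inst. H. Poincaré Probab. Statist.* 22, 1986.
17. F. Mies and A. Steland. Sequential Gaussian approximation for nonstationary time series in high dimensions. *Bernoulli* 29, 2023.
18. F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173, 2000.
19. I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.* 22, 1994.
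20. B. Rosén. Limit theorems for sampling from finite populations. *Ark. Mat.* 5, 1965.
21. A. I. Sakhanenko. Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed (in Russian). *Trudy Inst. Mat. (Novosibirsk)* 3, 1984.
22. P. Tian, F. Yang and P. Ding. Stratified permutational Berry–Esseen bounds and their applications to statistics. arXiv:2503.13986, 2025.
23. Y. Wang and X. Li. Rerandomization with diminishing covariate imbalance and diverging number of covariates. *Ann. Statist.* 50, 2022.
24. H. Ye and M. Austern. Computable bounds for strong approximations with applications. Preprint, 2025.
25. A. Yu. Zaitsev. Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments. *ESAIM Probab. Statist.* 2, 1998.
26. A. Zhai. A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. *Probab. Theory Related Fields* 170, 2018.
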